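\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Hy}{\mathbf{H}^5}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\av}{av}

\begin{document}
\title{The Paneitz constant does not characterize the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This article concerns the fourth order analogue of the Yamabe problem. The solution of the classical problem rests on the theorem of Aubin and Schoen that only the round conformal sphere has the largest possible Yamabe constant, see \cite{LP}. We show that the corresponding statement for the Paneitz operator is false, and that the associated variational problem may have no minimizer.

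We first recall the setting. Let $(M^n,g)$ be a closed connected Riemannian manifold, $n\ge5$, with Laplacian $\Delta\ge0$, Schouten tensor $A$ and $J=\operatorname{tr}A$. The {\it $Q$-curvature} and the {\it Paneitz operator} are
\[
Q=\Delta J-2|A|^2+\tfrac n2J^2,\qquad
Pu=\Delta^2u+\operatorname{div}\big((4A-(n-2)Jg)\nabla u\big)+\tfrac{n-4}2Qu .
\]
Throughout, $p=\frac{2n}{n+4}$ and $p'=\frac{2n}{n-4}$. The {\it Paneitz constant}
\[
Y_4(M,[g])=\inf_{0\ne u\in H^2(M)}\frac{\la u,Pu\ra}{\|u\|_{p'}^2}
\]
is a conformal invariant. For $u>0$, the quotient is $\frac{n-4}2$ times the volume-normalized total $Q$-curvature of $u^{4/(n-4)}g$. Concentrating test functions give the {\it Aubin inequality}
\begin{equation}\label{aubin}
Y_4(M,[g])\le S:=Y_4(\bS^n).
\end{equation}
If this inequality is strict, the infimum is attained, cf.\ \cite{DHL}.

Strict inequality is known in several cases. Esposito and Robert \cite{ER} proved it when $n\ge8$ and $g$ is not locally conformally flat. It also holds whenever the Yamabe constant is nonnegative and $M$ is not conformally round, as one sees by testing with a Yamabe metric \cite{Ra}. For positive Yamabe constant, and under further positivity assumptions, there is a well developed existence theory based on positive mass theorems for $P$, see \cite{QR}, \cite{HR}, \cite{GM}, \cite{HY}, \cite{GHL}. When $P>0$ and either $n\le7$ or $g$ is locally conformally flat, it is enough that the mass be positive at one point, see \cite{HPP}. Raske \cite{Ra} asked in 2008 whether equality in \eqref{aubin} characterizes the sphere without any assumption on the Yamabe constant.

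We answer this in the negative. In each of the dimensions $n=5,6,7$ we find infinitely many closed locally conformally flat manifolds, with infinite fundamental group and constant positive $Q$-curvature, on which
\begin{equation}\label{main}
\la u,Pu\ra>S\,\|u\|_{p'}^2\qquad\mbox{for every } 0\neq u\in H^2(M).
\end{equation}
Thus $Y_4(M,[g])=Y_4(\bS^n)$, and the infimum is not attained (Theorem~\ref{thm:ex}). For $n=5$ the examples are hyperbolic. The closest earlier result known to us is in CR geometry, where Cheng, Malchiodi and Yang \cite{CMY} found the same phenomenon for the CR Yamabe constant of Rossi spheres. Those are perturbations of the standard sphere, whereas any example here must have negative Yamabe constant. We do not decide whether there are examples with $n\ge8$; by \cite{ER} they would have to be locally conformally flat.

Our manifolds are quotients of $\Hy\times F$, where $F$ is a point, a circle or a $2$-sphere. On these spaces the Green kernel of $P$ is smaller than the Euclidean one, so the sharp Hardy--Littlewood--Sobolev inequality holds with a remainder. This remainder absorbs the errors made in passing to a closed quotient, provided the hyperbolic factor has large injectivity radius and first eigenvalue uniformly above $15/4$. The bottom of the spectrum of $\Hy$ is $4$, so this is a strong requirement. We meet it with lattices in a division algebra.

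The plan is the following. In \S2 we compute the Green kernels of the model spaces, and in \S3 we prove the sharp inequality on them. It is transferred to closed quotients in \S4. The examples are constructed in \S5.

\section{The model spaces}
From now on $n\in\{5,6,7\}$, and $\Hy$ is hyperbolic space of curvature $-1$. We set $Z=\Hy\times F$, where
\[
F=\{\mathrm{pt}\}\ \ (n=5),\qquad F=\R/\tfrac{4\pi}3\mathbb Z\ \ (n=6),\qquad F=\bS^2\ \ (n=7).
\]
For two points of $Z$, let $r$ and $\psi$ be the distances between their projections to $\Hy$ and to $F$. A {\it kernel} is a function $k(r,\psi)$. We use the same letter for the integral operator it defines.

\subsection{The Paneitz operator}
The space $Z$ is locally conformally flat. Its Schouten tensor is $-\frac12g$ along $\Hy$ and $\frac12g$ along $F$. Hence $J=\frac{n-10}2$, $Q=\frac n2(J^2-1)>0$, and
\[
P=\Delta^2+\big((n-2)J+2\big)\Delta_{\Hy}+\big((n-2)J-2\big)\Delta_F+\tfrac{n-4}2Q .
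\]
Suppose that $\Delta_{\Hy}\phi=(4-s^2)\phi$ and $\Delta_FY=\big(B^2-\frac{(n-6)^2}4\big)Y$ with $B\ge0$. Then $P$ multiplies $\phi\otimes Y$ by
\begin{equation}\label{symbol}
P(s,B)=\big((B+1)^2-s^2\big)\big((B-1)^2-s^2\big).
\end{equation}
The values of $B$ are $\frac12$ if $n=5$, $\frac32\ell$ if $n=6$, and $\ell+\frac12$ if $n=7$, where $\ell=0,1,2,\dots$. In every case
\begin{equation}\label{gapB}
|B-1|\ge\tfrac12 .
\end{equation}
This is the reason for our choice of the length of the circle.

An integrable kernel $k$ of compact support multiplies $\phi\otimes Y$ by its spherical transform
\[
\hat k(s,B)=\int_Zk\,\Phi_s(r)\Psi_B(\psi).
\]
Here $\Phi_s$ and $\Psi_B$ are the radial eigenfunctions equal to $1$ at the origin. Recall that $|\Psi_B|\le1$, and that for $0<\theta<2$,
\begin{equation}\label{spherical}
|\Phi_s(r)|\le\Phi_\theta(r)\le C_\theta e^{(\theta-2)r}\qquad\mbox{if }|\operatorname{Re}s|\le\theta .
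\end{equation}

\subsection{The Green kernel}
For $\beta>0$, the operator $(\Delta_{\Hy}-4+\beta^2)^{-1}$ has kernel
\[
R_\beta(r)=\frac{e^{-\beta r}(\beta\sinh r+\cosh r)}{8\pi^2\sinh^3r},
\]
whose spherical transform on $\Hy$ is $(\beta^2-s^2)^{-1}$ for $|\operatorname{Re}s|<\beta$. Put $g_B=(R_{|B-1|}-R_{B+1})/4B$ for $B>0$, and $g_0=-\frac12\partial_\beta R_\beta|_{\beta=1}$. Then $g_B$ has transform $1/P(s,B)$ for $|\operatorname{Re}s|<|B-1|$. Explicitly,
\[
16\pi^2g_B=\begin{cases}
e^{-Br}/\sinh r& B\ge1,\\
e^{-r/2}/\sinh r-\frac14\cosh^{-3}(r/2)& B=\frac12,\\
1/\sinh r-h(r)& B=0,
\end{cases}
\qquad h(r)=\frac{\sinh r\cosh r-r}{\sinh^3r}.
\]
The functions $g_{1/2}$ and $g_0$ are positive. At infinity they are comparable to $e^{-5r/2}$ and $re^{-3r}$, so neither is integrable on $\Hy$.

The Green kernel $G$ of $Z$ is the sum over $B$ of $g_B(r)$ times the kernel of the corresponding spectral projection of $F$. Using the Poisson kernels of the circle and the sphere, we find
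\begin{align}
G&=\frac1{32\pi^2}\Big(\frac1{\sinh\frac r2}-\frac1{\cosh\frac r2}-\frac1{2\cosh^3\frac r2}\Big)&&(n=5),\label{G5}\\
G&=\frac3{64\pi^3}\Big(\frac{\sinh\frac{3r}2}{\sinh r\,(\cosh\frac{3r}2-\cos\frac{3\psi}2)}-h(r)\Big)&&(n=6),\label{G6}\\
G&=\frac1{32\pi^3}\Big((2\cosh r-2\cos\psi)^{-3/2}-(2\cosh r+2)^{-3/2}\Big)&&(n=7).\label{G7}
\end{align}
In each case, $G$ and all its derivatives are $O(e^{-5r/2})$ as $r\to\infty$.

\subsection{The Euclidean kernel}
Let $Z_0=\Hy\times\bS^{n-5}$, where the sphere has radius $1$. Write the points of $\R^n\setminus\R^4$ as $\xi=(w,t\omega)$ with $w\in\R^4$, $t>0$ and $\omega\in\bS^{n-5}$. Then $t^{-2}|d\xi|^2$ is the metric of $Z_0$, and
\[
|\xi-\xi'|^2=2tt'(\cosh r-\cos\psi),\qquad\cos\psi=\omega\cdot\omega'.
\]
Multiplication by $t^{(n+4)/2}$ is an isometry from $L^p(\R^n)$ to $L^p(Z_0)$. It carries the quadratic form of $\Delta_{\R^n}^{-2}$ to that of
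\[
G_0=c_n(2\cosh r-2\cos\psi)^{-\frac{n-4}2},\qquad c_5=\frac1{16\pi^2},\quad c_6=\frac1{16\pi^3},\quad c_7=\frac1{32\pi^3}.
\]
Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Li} therefore reads
\[
\delta(f):=S^{-1}\|f\|_p^2-\la f,G_0f\ra\ge0,\qquad f\in L^p(Z_0).
\]
Its extremals are the multiples of $(\lambda^2+|\xi-\xi_0|^2)^{-(n+4)/2}$. On $Z_0$ these become
\begin{equation}\label{bubble}
U=\alpha\,(\cosh r-\tau\cos\psi)^{-\frac{n+4}2},\qquad\alpha\in\R,\quad0\le\tau<1,
\end{equation}
with $r$ and $\psi$ measured from some point of $Z_0$. We use Carlen's stability theorem \cite{Ca}, which is dual to that of \cite{CFW}: there is a constant $C=C(n)$ such that
\begin{equation}\label{stab}
\inf_U\|f-U\|_p^2\le C\,\delta(f)\qquad\mbox{for all } f\in L^p(Z_0).
\end{equation}

\section{A sharp inequality on the model spaces}
Let $W$ be the kernel which equals $1$ for $r\le4$ and $0$ otherwise.

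\subsection{Pointwise comparison}
Set $a\equiv1$ if $n=5$ or $7$. If $n=6$, so that $0\le\psi\le\frac{2\pi}3$, set
\[
a(\psi)=\frac{(\pi-\varphi)\cos\varphi+\sin\varphi}\pi,\qquad\varphi=\tfrac34\psi\in[0,\tfrac\pi2].
\]

\begin{lem}\label{lem:point}
There is $c_0>0$ such that $|G|+c_0W\le a\,G_0$ on $Z$.
\end{lem}
\begin{proof}
For $n=5,7$, formulas \eqref{G5} and \eqref{G7} show that $G\ge0$ and that $G_0-G$ is a positive continuous function of $r\ge0$. (For $n=5$, expand $1/\sinh\frac r2$ in powers of $1/\cosh\frac r2$.)

Let $n=6$. With $c=\cosh r$, we have $(\sinh r\cosh r-r)'=2\sinh^2r$ and
\[
\Big(\frac{\sinh^3r}{c+\frac12}\Big)'=\Big(2-\frac{c-1}{2(c+\frac12)^2}\Big)\sinh^2r,\qquad0\le\frac{c-1}{2(c+\frac12)^2}\le\frac1{12}.
\]
Hence $h_0\le h\le\frac{24}{23}h_0$, where $h_0=(c+\frac12)^{-1}$. Now put
\[
x=\cosh\tfrac r2\ge1,\quad y=\cos\tfrac\psi2\in[\tfrac12,1],\quad z=\cos\tfrac{3\psi}2=4y^3-3y,\quad q=4x^2+4xy+4y^2-3 .
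\]
Then $h_0=2/(4x^2-1)$ and $\cosh\frac{3r}2-z=(x-y)q$, so \eqref{G6} gives
\[
\frac G{G_0}=T(x,y)-3(h-h_0)(x^2-y^2),\qquad T(x,y)=\frac{3(x+y)}{2x}\cdot\frac{4x^2+4xz+1}{q\,(4x^2-1)}\ge0 .
\]
It follows that $-\frac3{46}\le G/G_0\le T$.

The second factor of $T$ is nonincreasing in $x$. Indeed, $4x^2+4xz+1=|2x+e^{3i\psi/2}|^2$ and $0<q\le(2x+y)^2$, so its logarithmic derivative is at most
\[
\frac4{2x-1}-\frac4{2x+1}-\frac{8x}{4x^2-1}\le0 .
\]
Next, $\sin^2\varphi=\frac12(1-y)(2y+1)^2$. With $v=(2y+1)^{-1}\in[\frac13,\frac12]$, this yields
\[
1-T(1,y)=(2v+2v^2-4v^3-3v^4)\sin^2\varphi\ge\tfrac{19}{27}\sin^2\varphi,
\]
because the polynomial is concave on this interval, with end values $\frac{19}{27}$ and $\frac{13}{16}$. Since $\frac{x+y}{x(1+y)}\le1-\frac{x-1}{3x}$, we obtain
\begin{equation}\label{ratio}
-\frac3{46}\le\frac G{G_0}\le\Big(1-\frac{19}{27}\sin^2\varphi\Big)\Big(1-\frac{x-1}{3x}\Big).
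\end{equation}

On the other hand,
\begin{equation}\label{alow}
a\ge1-(1-\tfrac1\pi)\sin^2\varphi .
\end{equation}
To see this, note that the difference of the two sides vanishes at $\varphi=0$ and $\varphi=\frac\pi2$. Its derivative is $\sin\varphi$ times the concave function $2(1-\frac1\pi)\cos\varphi-1+\frac\varphi\pi$, which is positive at $0$. So the difference first increases and then decreases.

Finally, $1-\frac1\pi<\frac{19}{27}$ and $\frac3{46}<\frac1\pi$. Thus \eqref{ratio} and \eqref{alow} show that $a-|G|/G_0$ is nonnegative, and is at least a positive multiple of $r^2+\psi^2$ for $r\le4$. In that region $G_0$ is comparable to $(r^2+\psi^2)^{-1}$.
\end{proof}

\subsection{Remainder terms}
For $E\subset\Hy$, write $\|f\|_E$ for the $L^p$ norm of $f$ on the set of points lying over $E$.

\begin{prop}\label{prop:model}
There is $c_1>0$ such that for all $0\le f\in L^p(Z)$, and all measurable $E,E'\subset\Hy$ at distance at least $2$ from each other,
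\begin{equation}\label{model}
\la f,(|G|+c_1W)f\ra\le S^{-1}\|f\|_p^2-c_1\min\{\|f\|_E,\|f\|_{E'}\}^2 .
\end{equation}
\end{prop}
\begin{proof}
Write $\mu(f)$ for the minimum in \eqref{model}. We first show that for $f\ge0$ on $Z_0$,
\begin{equation}\label{tail}
\mu(f)^2\le C\big(\delta(f)+\la f,Wf\ra\big).
\end{equation}
Let $U$ be as in \eqref{bubble}, and let $\Omega$ be the set where $r<1$. On $\Omega$ we have $|U|\ge|\alpha|/C$. Off $\Omega$ we have $|U|^p\le C|\alpha|^pe^{-nr}$, which is integrable since $n>4$. Hence $\|U\|_{L^p(\Omega^c)}\le C\|U\|_{L^1(\Omega)}$, and so
\[
\|f\|_{L^p(\Omega^c)}\le C\|f\|_{L^1(\Omega)}+C\|f-U\|_p .
\]
One of $E,E'$ misses the projection of $\Omega$, and $\|f\|_{L^1(\Omega)}^2\le\la f,Wf\ra$. Thus \eqref{tail} follows from \eqref{stab}.

If $n=5$ or $7$, then $Z$ is a component of $Z_0$. Extending $f$ by zero, Lemma~\ref{lem:point} gives
\[
S^{-1}\|f\|_p^2-\la f,|G|f\ra\ge\delta(f)+c_0\la f,Wf\ra .
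\]
Together with \eqref{tail}, this proves \eqref{model}.

Let $n=6$. For $t\in F$, define a function on $Z_0=\Hy\times\R/2\pi\mathbb Z$ by
\[
f_t(\cdot,\omega)=\sqrt2\,\cos(\tfrac34\omega)\,f(\cdot,t+\omega)\quad\mbox{for }|\omega|\le\tfrac{2\pi}3,
\]
and $f_t=0$ elsewhere. Denote the average over $t$ by $\av$. Then
\[
\av\|f_t\|_p^2\le\|f\|_p^2,\qquad\av\la f_t,G_0f_t\ra\ge\la f,aG_0f\ra,\qquad\la f_t,Wf_t\ra\le2\la f,Wf\ra .
\]
The first is Jensen's inequality for the probability measure $f^p/\|f\|_p^p$, since $p<2$. The second holds because $G_0>0$ and
\[
\frac3{4\pi}\int_{-2\pi/3}^{2\pi/3-\psi}2\cos(\tfrac34\omega)\cos(\tfrac34(\omega+\psi))\,d\omega=a(\psi).
\]
The third is clear. By Lemma~\ref{lem:point},
\[
S^{-1}\|f\|_p^2-\la f,|G|f\ra\ge\av\delta(f_t)+c_0\la f,Wf\ra .
\]
In view of \eqref{tail}, it remains to check that $\mu(f)^2\le C\av\mu(f_t)^2$. Since $|\cos|^p\ge\cos^2$, there are $\kappa\in[0,1]$ and $t_0\in\R$ with
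\[
\|f_t\|_E^p\ge\tfrac12\big(1+\kappa\cos(\tfrac32t-t_0)\big)\|f\|_E^p .
\]
So $\|f_t\|_E^p\ge\frac14\|f\|_E^p$ on at least two thirds of $F$. The same is true for $E'$, and both bounds hold on at least one third of $F$.
\end{proof}

\section{Closed quotients}
Let $\Lambda$ be the following group of isometries of $F$: the trivial group if $n=5$, the rotation group of order $3$ if $n=6$, and the rotation group of a regular tetrahedron if $n=7$. The last group acts irreducibly on $\R^3$, so it fixes no nonzero spherical harmonic of degree $1$ or $2$. Thus in every case,
\begin{equation}\label{inv}
\mbox{a nonconstant $\Lambda$-invariant eigenfunction on $F$ has } B\ge\tfrac72 .
\end{equation}
Fix $\theta\in(0,\frac12)$. In this section, $X$ is a closed connected hyperbolic $5$-manifold with a free isometric action of $\Lambda$, whose first nonzero eigenvalue satisfies
\begin{equation}\label{gap}
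\lambda_1(X)\ge4-\theta^2 .
\end{equation}
We consider $M=(X\times F)/\Lambda$. This is a flat bundle over $\bar X=X/\Lambda$ and a quotient of $Z$ by a group $\Gamma\cong\pi_1(\bar X)$. A compactly supported kernel on $Z$ acts on $M$ by summation over $\Gamma$.

\subsection{Truncating the Green kernel}
\begin{lem}\label{lem:trunc}
The Paneitz operator of $M$ is positive. For every $\varepsilon>0$ there is $R=R(n,\theta,\varepsilon)\ge4$ such that
\[
\la f,P^{-1}f\ra\le\big\la|f|,(\mathbf 1_{r\le R}|G|+\varepsilon W)|f|\big\ra\qquad\mbox{for all } f\in L^p(M).
\]
\end{lem}
\begin{proof}
Identify functions on $M$ with $\Lambda$-invariant functions on $X\times F$, and decompose them into joint eigenspaces of the two Laplacians. By \eqref{inv} and \eqref{gap}, the pairs $(s,B)$ which occur are of three kinds:
\begin{itemize}
\item[a)] $s^2\le\theta^2$;
\item[b)] $s=2$ and $B\ge\frac72$;
\item[c)] $s=2$ and $B\in\{0,\frac12\}$, corresponding to the constants.
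\end{itemize}
Both factors in \eqref{symbol} are positive in cases a) and b), by \eqref{gapB}. Both are negative in case c). Hence $P>0$.

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, and put $G_R=\chi(r-R)G$. Let $\lambda$ be the eigenvalue of $\Delta$ belonging to $(s,B)$. We claim that for large $R$,
\begin{equation}\label{mult}
1/P(s,B)\le\hat G_R(s,B)+\eta_R(1+\lambda)^{-4},
\end{equation}
where $\eta_R$ depends only on $n,\theta,R$ and tends to $0$ as $R\to\infty$.

In case a), $1/P-\hat G_R$ is the spherical transform of $G-G_R$. Integrating by parts, and using \eqref{spherical} and the decay of $G$, we get
\[
(1+\lambda)^4\,|1/P-\hat G_R|\le\int_Z\big|(1+\Delta)^4(G-G_R)\big|\,\Phi_\theta\le C\int_{R-1}^\infty e^{(\theta-\frac12)r}\,dr .
\]
In the other two cases $\Phi_s=1$, so $\hat G_R=\int_{\Hy}\chi(r-R)g_B$. In case b), $\int_{\Hy}g_B=1/P$, so the error is at most $Ce^{-(B-3)(R-1)}$, while $\lambda\le B^2$. In case c), $\hat G_R\to+\infty$ because $g_B$ is positive and not integrable. This proves \eqref{mult}.

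Now let $v(\tau)=\big((\tau-\sin\tau)/\tau^3\big)^4$. This function is positive and comparable to $(1+\tau^2)^{-4}$ on $\R$. Its Fourier transform is supported in $[-4,4]$, since
\[
\frac{\tau-\sin\tau}{\tau^3}=\frac14\int_{-1}^1(1-|t|)^2\cos(\tau t)\,dt .
\]
By finite propagation speed, the kernel $V$ of $v(\sqrt\Delta)$ on $Z$ is supported in $r\le4$, and its sum over $\Gamma$ is the kernel of $v(\sqrt\Delta)$ on $M$. Moreover $V$ is bounded, because $(1+\Delta)^{-2}$ maps $L^2(Z)$ to $L^\infty(Z)$ when $n<8$. So $|V|\le CW$.

By \eqref{mult}, $P^{-1}\le G_R+C\eta_RV$ as quadratic forms on $L^2(M)$. Taking absolute values of the kernels, and $R$ large, gives the lemma for $f\in L^2$. The general case follows by density.
\end{proof}

\subsection{Localization}
The next step compares a global constant with a local one. It uses the splitting argument of Brezis--Lieb \cite{BL} and Lions \cite{Lio}; see \cite[\S3]{ACM} for its form for Yamabe functionals. The last term of \eqref{model} allows us to conclude with no loss in the constant.

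\begin{prop}\label{prop:loc}
Let $R\ge4$ and $K=\mathbf 1_{r\le R}|G|+c_1W$. If the injectivity radius of $\bar X$ exceeds a constant depending only on $n$ and $R$, then
\[
\la f,Kf\ra\le S^{-1}\|f\|_p^2\qquad\mbox{for all } 0\le f\in L^p(M).
\]
\end{prop}
\begin{proof}
Suppose that $f$ is supported over a ball of radius $\rho$ in $\bar X$, and that the injectivity radius exceeds $\rho+R$. Then $f$ lifts to $Z$ with the same values of $\|f\|_p$ and $\la f,Kf\ra$, so \eqref{model} applies to it.

Let $\Theta$ be the supremum of $\la f,Kf\ra$ over all $f\ge0$ on $M$ with $\|f\|_p=1$. For such an $f$ and $y\in\bar X$, let $f^y$ be its restriction to the points over $B(y,2R)$. Write $v_\rho$ for the volume of a ball of radius $\rho$ in $\Hy$. Since $K$ vanishes for $r>R$,
\begin{equation}\label{nonvan}
\la f,Kf\ra\le\frac1{v_R}\int_{\bar X}\la f^y,Kf^y\ra\,dy\le\frac1{Sv_R}\int_{\bar X}\|f^y\|_p^2\,dy\le C_1\max_y\|f^y\|_p^{2-p},
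\end{equation}
where $C_1=v_{2R}/(Sv_R)$. In particular $\Theta\le C_1$. As $K\ge0$, polarization gives $\la f_1,Kf_2\ra\le2C_1\|f_1\|_p\|f_2\|_p$ for all $f_1,f_2\ge0$.

We now fix constants depending only on $n$ and $R$. Put
\[
m_0=(v_R/v_{2R})^{1/(2-p)},\qquad\kappa=1-(1-m_0^p)^{(2-p)/p}>0 .
\]
By Young's inequality there is $C_2$ such that
\begin{equation}\label{young}
4C_1bm\le\kappa S^{-1}m^p+C_2b^{p'}\qquad\mbox{for all } b,m\ge0 .
\end{equation}
Since $p'>2$, we can choose an integer $\nu$ so large that $b^p\le1/\nu$ implies $b\le m_0$ and $C_2b^{p'}\le c_1b^2$. Assume that the injectivity radius exceeds $(\nu+4)R$.

Suppose that $\Theta>S^{-1}$, and take any $f\ge0$ with $\|f\|_p=1$ and $\la f,Kf\ra\ge S^{-1}$. By \eqref{nonvan}, some ball $E=B(y,2R)$ has $\|f\|_E\ge m_0$. Among the $\nu$ disjoint annuli
\[
B(y,(j+3)R)\setminus B(y,(j+2)R),\qquad1\le j\le\nu,
\]
choose one, $E'$, for which $b:=\|f\|_{E'}$ satisfies $b^p\le1/\nu$. For this $j$, let $f_1$ be the part of $f$ over $B(y,(j+3)R)$. Set $f_2=f-f_1$ and $m=\|f_2\|_p$.

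Only the part of $f_1$ over $E'$ contributes to $\la f_1,Kf_2\ra$. Applying \eqref{model} to $f_1$, we get
\[
\la f,Kf\ra\le S^{-1}\|f_1\|_p^2-c_1b^2+4C_1bm+\Theta m^2 .
\]
Since $\|f_1\|_p^p+m^p=1$ and $\|f_1\|_p\ge m_0$, we also have
\[
\|f_1\|_p^2+m^2\le\|f_1\|_p^p+(1-\kappa)m^p=1-\kappa m^p .
\]
Combining these two inequalities with \eqref{young} yields
\[
\la f,Kf\ra\le\Theta-(\Theta-S^{-1})m_0^2-\kappa\Theta m^p-c_1b^2+4C_1bm\le\Theta-(\Theta-S^{-1})m_0^2 .
\]
This contradicts the definition of $\Theta$.
\end{proof}

\subsection{Conclusion}
\begin{thm}\label{thm:gen}
Let $n\in\{5,6,7\}$ and $0<\theta<\frac12$. Suppose that $X$ satisfies \eqref{gap}, and that the injectivity radius of $X/\Lambda$ exceeds a constant depending only on $n$ and $\theta$. Then \eqref{main} holds on $M=(X\times F)/\Lambda$. The Paneitz constant of $M$ equals $S$ and is not attained. The same is true of the infimum over positive functions.
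\end{thm}
\begin{proof}
Choose $R$ by Lemma~\ref{lem:trunc} with $\varepsilon=c_1/2$, and then apply Proposition~\ref{prop:loc}. For $0\ne f\in L^p(M)$ we obtain
\[
\la f,P^{-1}f\ra\le S^{-1}\|f\|_p^2-\tfrac{c_1}2\la|f|,W|f|\ra<S^{-1}\|f\|_p^2 .
\]
Let $u\in H^2(M)$ with $\|u\|_{p'}=1$, and take $f=|u|^{p'-2}u$, so that $\|f\|_p=1$. Since $P>0$,
\[
1=\la u,f\ra^2\le\la u,Pu\ra\la f,P^{-1}f\ra<S^{-1}\la u,Pu\ra .
\]
This is \eqref{main}. Conversely, $S$ is approached on $\R^n$ by nonnegative smooth functions of compact support. Rescaling these into a conformal chart of $M$, and adding small positive constants, shows that both infima equal $S$.
\end{proof}

\section{Examples}
It remains to find hyperbolic manifolds to which Theorem~\ref{thm:gen} applies. For general congruence quotients of $\Hy$, the spectral bound of Bergeron and Clozel \cite{BC} leaves room for the exceptional eigenvalue $3$, where the Paneitz operator of $\Hy$ is negative. We exclude it by using an algebra which stays a division algebra at a prime not dividing the level. This device is familiar from the cohomology of unitary Shimura varieties, cf.\ \cite{Cl}.

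\subsection{Lattices in a division algebra}
Let $D$ be the central division algebra of degree $4$ over $\Q$ with local invariants $\frac14$ at $2$ and $3$, $\frac12$ at $\infty$, and $0$ elsewhere. Then $D\otimes\Q_2$ is a division algebra, and $D\otimes\R=M_2(\mathbb H)$, where $\mathbb H$ denotes the quaternions. Let $\cO$ be a maximal order. Its elements of reduced norm $1$ form a cocompact lattice in $\SL_2(\mathbb H)\cong\mathrm{Spin}(5,1)$. Set
\[
\Gamma(N)=\{\gamma\in\cO:\Nrd\gamma=1,\ \gamma-1\in N\cO\},\qquad X_N=\Gamma(N)\backslash\Hy .
\]

Let $N\ge3$, and let $1\ne\gamma\in\Gamma(N)$ have minimal displacement $l\ge0$ on $\Hy$. The eigenvalues of $\gamma$ in $M_4(\mathbb C)$ have moduli $e^{\pm l/2}$, each twice. As $D$ is a division algebra, $\Nrd(\gamma-1)$ is a nonzero multiple of $N^4$. Hence $N^4\le16\cosh^4(l/4)$, and
\begin{equation}\label{syst}
l\ge4\log(N/2)>0 .
\end{equation}
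In particular $\Gamma(N)$ acts freely, and $X_N$ is a closed hyperbolic manifold.

\subsection{The first eigenvalue}
Let $\bA$ be the ad\`eles of $\Q$. We need the following four results.
\begin{itemize}
\item[i)] (Badulescu--Renard \cite{BR}.) To each irreducible $\pi'\subset L^2(\R_{>0}D^\times\backslash D_\bA^\times)$ corresponds a discrete automorphic representation $\pi$ of $\GL_4(\bA)$. At every place $v$, the characters of $\pi_v$ and $\pi'_v$ agree, up to a constant sign, on regular semisimple elements with the same characteristic polynomial.
\item[ii)] (M{\oe}glin--Waldspurger \cite{MW}.) Such a $\pi$ is cuspidal, or one-dimensional, or a quotient of the induced representation $\sigma|\det|^{1/2}\times\sigma|\det|^{-1/2}$, with $\sigma$ a unitary cuspidal representation of $\GL_2(\bA)$.
\item[iii)] (Kim \cite{Ki}.) If $\pi$ is unitary and cuspidal, there is an isobaric sum of unitary cuspidal representations, of total degree $6$, whose Langlands parameter at $\infty$ is the exterior square of that of $\pi_\infty$.
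\item[iv)] (The Luo--Rudnick--Sarnak bound, extended to all places by M\"uller--Speh \cite{MS}.) For a unitary cuspidal representation of $\GL_m(\bA)$, every irreducible summand of a local Langlands parameter is a unitary one twisted by $|\cdot|^x$, with $x$ real and $|x|\le\frac12-\frac1{m^2+1}$.
\end{itemize}

\begin{prop}\label{prop:gap}
If $N\ge3$ is odd, then $\lambda_1(X_N)\ge4-\big(\frac12-\frac1{37}\big)^2$.
\end{prop}
\begin{proof}
Let $\lambda>0$ be an eigenvalue. The manifold $X_N$ is a component of
\[
\R_{>0}D^\times\backslash D_\bA^\times/\mathrm{Sp}(2)K(N),
\]
where $K(N)$ is the principal congruence subgroup of level $N$ in $\widehat\cO^\times$. So there is a $\pi'$ as in i) with a nonzero $\mathrm{Sp}(2)K(N)$-fixed vector on which the Laplacian acts by $\lambda$. Since $\lambda>0$, $\pi'_\infty$ is not one-dimensional, and hence neither is $\pi$.

We show that $\pi$ is cuspidal. As $N$ is odd, $\pi'_2$ has a vector fixed by $\cO_2^\times$. This subgroup is normal in $(D\otimes\Q_2)^\times$ with cyclic quotient, so $\pi'_2=\chi\circ\Nrd$ for a unitary character $\chi$. On the elliptic set, the character of $\pi_2$ is therefore $\pm$ that of the twisted Steinberg representation $\chi\mathrm{St}_4$.

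In the Grothendieck group, $\pi_2$ is an integer combination of standard modules with the same cuspidal support. The characters of the properly induced ones vanish on the elliptic set, while those of essentially square-integrable representations are linearly independent there. Hence $\pi_2$ has the cuspidal support of $\chi\mathrm{St}_4$, namely $\{\chi|\cdot|^{\pm1/2},\chi|\cdot|^{\pm3/2}\}$. In the third case of ii), $\sigma_2$ would then have cuspidal support $\{\chi|\cdot|,\chi|\cdot|^{-1}\}$. No unitary representation of $\GL_2(\Q_2)$ has this support. So $\pi$ is cuspidal.

It follows that $\pi_\infty$ is generic, hence irreducibly induced from essentially square-integrable representations of groups $\GL_1(\R)$ and $\GL_2(\R)$. A regular semisimple element of $\GL_2(\mathbb H)$ has no real eigenvalue. If a factor $\GL_1(\R)$ occurred, the character of $\pi'_\infty$ would therefore vanish. Thus
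\[
\pi_\infty=\delta_{k_1}|\det|^{t_1}\times\delta_{k_2}|\det|^{t_2},
\]
where $\delta_k$ is the unitary discrete series of weight $k\ge2$ which is trivial on $\R_{>0}$. The central character gives $t_1+t_2=0$.

The transfer of characters commutes with parabolic induction \cite{BR}. So $\pi'_\infty$ is induced from the representations of $\mathbb H^\times$ of dimensions $k_1-1$ and $k_2-1$, twisted by $\Nrd^{t_1}$ and $\Nrd^{t_2}$. It has an $\mathrm{Sp}(2)$-fixed vector only if $k_1=k_2=2$. The element $\operatorname{diag}(e^{l/2},e^{-l/2})$ translates by $l$, and the inducing character takes the value $e^{(t_1-t_2)l}$ on it. Hence
\[
\lambda=4-s^2,\qquad s=t_1-t_2=2t_1 .
\]
The parameter of $\delta_2|\det|^{t_1}$ has determinant $|\cdot|^{2t_1}=|\cdot|^s$. This character is a summand of the exterior square of the parameter of $\pi_\infty$. By iii) and iv), $|\operatorname{Re}s|\le\frac12-\frac1{37}$.
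\end{proof}

\subsection{Manifolds with the Paneitz constant of the sphere}
\begin{thm}\label{thm:ex}
For each $n\in\{5,6,7\}$ there are infinitely many conformally inequivalent closed locally conformally flat manifolds $(M^n,g)$ with the following properties:
\begin{itemize}
\item[i)] $\pi_1(M)$ is infinite, $P$ is positive, and $Q$ is a positive constant;
\item[ii)] $Y_4(M,[g])=Y_4(\bS^n)$, and this infimum is not attained in $H^2(M)$;
\item[iii)] the infimum of the normalized total $Q$-curvature over $[g]$ is the value for the round sphere, and no metric in $[g]$ attains it.
\end{itemize}
For $n=5$ they are hyperbolic. For $n=6$ and $7$ they are flat circle and $2$-sphere bundles over hyperbolic $5$-manifolds.
\end{thm}
\begin{proof}
The tetrahedral group can be realized by signed permutation matrices in $\SL_3(\mathbb Z)$, and it contains an element of order $3$. So in each dimension we may regard $\Lambda$ as a subgroup of $\SL_4(\mathbb F_5)$. Let $N\ge7$ be prime. Since $D$ splits at $5$, strong approximation shows that reduction modulo $5$ maps $\Gamma(N)$ onto $\SL_4(\mathbb F_5)$, with kernel $\Gamma(5N)$.

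Thus $\Lambda$ acts freely on $X=X_{5N}$, and $X/\Lambda$ covers $X_N$. By \eqref{syst}, the injectivity radius of $X/\Lambda$ is at least $2\log(N/2)$. By Proposition~\ref{prop:gap}, $X$ satisfies \eqref{gap} with $\theta=\frac12-\frac1{37}$. Theorem~\ref{thm:gen} therefore applies to $M=(X\times F)/\Lambda$ for all large $N$, and gives i)--iii).

For fixed $n$, these manifolds have the same constant negative scalar curvature, and their volumes tend to infinity. Such a metric is unique in its conformal class, so infinitely many of them are conformally inequivalent.
\end{proof}

\end{document}
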